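\documentclass[11pt,letterpaper]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\QP}{\mathrm{QP}}
\newcommand{\cL}{\mathcal L}

\title{Tight Hardness of Group Steiner Forest\\ via Demands at Many Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\normalsize
In Group Steiner Forest, also called Generalized Connectivity, one must connect
given pairs of vertex sets as cheaply as possible. We prove that instances of
size $N$ cannot be approximated within $\log^{3-\varepsilon}N$, even on trees
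with unit costs, unless NP has quasi-polynomial-time algorithms. The previous
lower bound was $\log^{2-\varepsilon}N$. Our exponent matches the
$O(\log^3N)$ approximation that was recently derived from Submodular
Orienteering. If a demand may consist of any number of vertex sets, we show
that the optimal exponent is exactly four.

The additional logarithm comes from superimposing demands at many scales. In
the satisfiable case one solution serves all scales, whereas otherwise each
scale has to be paid for separately. The reduction is deterministic. In
particular, it removes the randomness from the Halperin--Krauthgamer lower
bound for Group Steiner Tree.
\end{abstract}

\section{Introduction}

An instance of Group Steiner Forest consists of an undirected graph on $n$
vertices, nonnegative edge costs $c$, and $d$ \emph{demands}. A demand is a pair
of vertex sets, which are called \emph{groups}. An edge set \emph{serves} a
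demand if one of its connected components meets both groups. The task is to
serve all demands at minimum cost. We denote this cost by $\OPT$ and the
encoding length of the instance by $N$.

The problem describes a network in which either end of a connection can be
placed at any of several locations. It was introduced as Generalized
Connectivity by Alon, Awerbuch, Azar, Buchbinder, and Naor~\cite{AAABN06}.
Singleton groups give Steiner Forest. If one group of every demand is the same
singleton, we obtain Group Steiner Tree.

Group Steiner Forest belongs to a family of problems that are approached by
Recursive Greedy and related methods. Much of this family was settled very
recently. For Submodular Orienteering, Chekuri and P\'al~\cite{CP05} had
obtained a logarithmic approximation in quasi-polynomial time. In polynomial
time, Rohwedder~\cite{Roh26} reached a subpolynomial rate and Belgi and
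Nutov~\cite{BN26} then reached $O(\log n)$. Group Steiner Tree now has an
$O(\log^2N)$ approximation in general graphs, see~\cite{BN26} and the references
there. The exponents one and two are optimal by the work of Halperin and
Krauthgamer~\cite{HK03}, see also~\cite{CP05}. Directed Steiner Tree and Santa
Claus, on the other hand, have no polylogarithmic approximation in polynomial
time under a variant of the Exponential Time Hypothesis~\cite{APV26}.

For Group Steiner Forest the exponent remained undetermined. Chekuri, Even,
Gupta, and Segev~\cite{CEGS11} gave an $O(\log^2n\log^2d)$ approximation. Belgi
and Nutov~\cite[Corollary~8]{BN26} improved this to $O(\log^3d)$ using their
orienteering algorithm. The best lower bound we know of is the
$\log^{2-\varepsilon}N$ inherited from Group Steiner Tree. With singleton groups,
both the tree and the forest problem have constant-factor approximations. One
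might therefore suspect that the third logarithm is an artifact of the
algorithm.

We show that it is necessary. Let $\QP$ denote deterministic time
$2^{\log^{O(1)}N}$, and let ETH denote the Exponential Time Hypothesis.

\begin{theorem}
\label{thm:main}
Let $\varepsilon>0$ be fixed. Unless $\NP\subseteq\QP$, no deterministic
quasi-polynomial-time algorithm approximates Group Steiner Forest within
\[
  \log^{3-\varepsilon}N .
\]
Under ETH there is a constant $\gamma>0$ such that no deterministic
polynomial-time algorithm achieves the rate $\gamma(\log N/\log\log N)^3$. Both
statements hold on trees with unit edge costs.
\end{theorem}

Since $n,d\le N$, the rates $\log^{3-\varepsilon}n$ and $\log^{3-\varepsilon}d$
are excluded as well.

Steiner Forest is often stated with sets of terminals instead of pairs, and the
two forms are equivalent. With groups they differ. In \emph{Multi-Group Steiner
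Forest}, a demand is a collection of at most $r$ groups, all of which must be
met by a single component. The number $r$ is part of the input. We determine
the exponent of this problem too.

\begin{theorem}
\label{thm:multi}
Multi-Group Steiner Forest has a deterministic polynomial-time algorithm with
approximation rate $O(\log n\,\log r\,\log^2d)\le O(\log^4N)$. Unless
$\NP\subseteq\QP$, no deterministic quasi-polynomial-time algorithm achieves
$\log^{4-\varepsilon}N$ for a fixed $\varepsilon>0$, even on trees with unit edge
costs.
\end{theorem}

The reduction of~\cite{HK03} samples its groups at random. The lower bounds
derived from it therefore assume that NP has no quasi-polynomial Las Vegas
algorithms. Our construction gives them under the weaker deterministic
assumption.

\begin{corollary}
\label{cor:deterministic}
Let $\varepsilon>0$ be fixed. Unless $\NP\subseteq\QP$, no deterministic
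quasi-polynomial-time algorithm approximates Submodular Orienteering within
$\log^{1-\varepsilon}N$, or Group Steiner Tree within $\log^{2-\varepsilon}N$.
The first statement holds for explicitly given coverage functions.
\end{corollary}

\subsection{Technical overview and comparison to previous reductions}

Two sources of logarithmic hardness are known for these problems. The first is
the Set Cover reduction of Lund and Yannakakis~\cite{LY94}. There, each element
is offered to half of the labels of a Label Cover constraint. Two consistent
labels cover all elements of the constraint, while any $K$ inconsistent ones
miss an element. This gives a gap of order $K$ and multiplies the size by
$2^{O(K)}$. The second is the recursion of Halperin and
Krauthgamer~\cite{HK03}, which nests Label Cover instances in a tree of depth
$H$. A consistent subtree of cost $H$ meets all groups. An inconsistent subtree
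of the same cost meets a random group only if a critical branching process
survives for $H$ generations, which has probability $O(1/H)$. The two gaps
multiply, while the logarithms of the sizes only add up.

Both effects already occur in Group Steiner Tree, so a third one must use the
fact that there is no common root. The algorithm of~\cite{BN26} suggests where
to look. It can find a cheap tree that meets one group of many demands, but it
may need the union of $t$ such trees before it meets both groups of many
demands. It loses a logarithm because it does not know the scale $t$. We make
all scales occur in the same instance.

Consider first a single scale $t$. Take $t$ disjoint copies of a gadget that
consists of a left and a right half. The solution selects labels in each half.
A demand chooses a constraint and a hash function with $t$ values. In copy $z$,
its left and right groups consist of the labels that hash to $z$. Consistent
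labels have the same hash value, so with one label per question each copy
serves a $1/t$ fraction of the demands. Inconsistent labels are hashed
independently. With $y$ of them per question, a copy serves a fraction of at
most
\[
  \min\{1,(y/t)^2\}.
\]
This gives no gap at all. Choosing $y=t$ in one copy is as effective, and as
expensive, as choosing consistent labels in all copies. However, it is
effective \emph{only} for $y$ close to $t$. If $y$ is much smaller, the two
halves rarely succeed together. If $y$ is much larger, most labels are wasted.

We therefore take $2^L$ copies. For each $t=2,4,\dotsc,2^L$ we divide them into
blocks of size $t$ and give every block its own demands of scale $t$. The
consistent solution serves all scales simultaneously. For an inconsistent
solution, the relevant measure of the progress made by one copy is
\[
  \sum_{t}t\min\{1,(y/t)^2\}\le 4y,
\]
whereas a consistent copy achieves $\sum_t t\cdot(1/t)=L$ with $y=1$. This is
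the third logarithm.

It remains to make this gap multiply with the other two. Interleaving them is
problematic. The scale argument needs Label Cover with soundness
$2^{-\Omega(L)}$, and using such an instance on all $H$ levels would give size
$2^{\Omega(HL)}$. We instead stack the constructions, with the Set Cover layer
on top, the scales in the middle, and the deep tree at the bottom. Each layer
uses only an upper bound on an expectation from the layer below it.

The bottom layer is described by the next lemma. A \emph{rooted subtree} is a
subtree that contains the root. A \emph{bundle} is a list of groups, and a
subtree \emph{covers} the bundle if it meets all of them.

\begin{restatable}{lemma}{testtree}
\label{lem:test}
Given a 3SAT formula of size $\nu$ and integers $2\le H\le\nu$ and $k\ge1$, we can
construct in deterministic time $2^{O((H\log H+\log k)\log\nu+k)}$ a rooted tree
$T$ with edge costs and a nonempty multiset of bundles such that:
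\begin{enumerate}
\item If the formula is satisfiable, some rooted subtree of cost at most $H+1$
  covers every bundle.
\item Otherwise, every rooted subtree $F$ covers at most the fraction
  $42\,(1+c(F))/(kH^2)$ of the bundles.
\item All bundles have the same length $\rho$, and $\rho=1$ if $k=1$. The costs
  lie in $(0,1]$ and have a common denominator that obeys the same bound as the
  running time.
\end{enumerate}
\end{restatable}

We use $k=1$ for Theorem~\ref{thm:main}. A large $k$ gives the fourth logarithm
in Theorem~\ref{thm:multi}. The recursive tree behind the lemma is that
of~\cite{HK03}. Their analysis controls exponentially small probabilities
throughout the recursion, and their groups are then sampled. We need the
recursion only up to an error of $1/\operatorname{poly}(H)$, because the Set
Cover gap is produced in a separate layer. At this accuracy, the random choices
can be replaced by an expander construction.

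\subsection{Other related work}

Garg, Konjevod, and Ravi~\cite{GKR00} gave the first polylogarithmic
approximation for Group Steiner Tree by rounding a flow relaxation on trees.
Halperin, Kortsarz, Krauthgamer, Srinivasan, and Wang~\cite{HKKSW07} proved a
nearly matching integrality gap, and the reduction of~\cite{HK03} is modeled on
their instance. For Group Steiner Forest, online algorithms were given by Naor,
Panigrahi, and Singh~\cite{NPS11}, and a fault-tolerant version was studied by
Chalermsook, Grandoni, and Laekhanukit~\cite{CGL15}.

Superimposing geometrically spaced scales, so that a solution is efficient for
only a few of them, is an established way to obtain a logarithmic gap. It
appears in the lower bounds for radio broadcast by Alon, Bar-Noy, Linial, and
Peleg~\cite{ABLP91} and for Unique Coverage by Demaine, Feige, Hajiaghayi, and
Salavatipour~\cite{DFHS08}. There the scale matters because an element must be
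covered exactly once. Our problem is monotone, and the scale matters because
two groups must be met in the same component.

\subsection{Notation}
\label{sec:notation}

\paragraph{Label Cover.}
An instance $\Phi$ consists of a bipartite multigraph $(U\cup V,E)$ without
isolated vertices, an alphabet $\Sigma$, and a map $\pi_e:\Sigma\to\Sigma$ for
every $e=(u,v)\in E$. We call its vertices \emph{questions} and its edges
\emph{constraints}. Let $\pi_{e,u}=\pi_e$ and let $\pi_{e,v}$ be the identity. A
labeling $\sigma:U\cup V\to\Sigma$ satisfies $e$ if
$\pi_{e,u}(\sigma(u))=\pi_{e,v}(\sigma(v))$. Let $w(q)=\deg(q)/|E|$ be the
probability that a random constraint contains $q$. Thus $\sum_qw(q)=2$.

The PCP theorem~\cite{AS98,ALMSS98} and parallel repetition~\cite{Raz98} give
the following. From a 3SAT formula of size $\nu$ and $0<\delta\le1/2$, one can
compute in deterministic time $\nu^{O(\log(1/\delta))}$ an instance $\Phi_\delta$
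with $|\Sigma|\le\delta^{-O(1)}$. If the formula is satisfiable, some labeling
satisfies all constraints. Otherwise, no labeling satisfies more than a
$\delta^3$ fraction.

Given lists $\cL(q)\subseteq\Sigma$, we call $(q,a)$ \emph{listed} if
$a\in\cL(q)$. A constraint $e=(u,v)$ \emph{agrees} if
$\pi_e(\cL(u))\cap\cL(v)\ne\emptyset$. For an unsatisfiable formula, all lists in
$\Phi_\delta$ satisfy
\begin{equation}
\label{eq:lists}
  \Prob_e[e\text{ agrees}]\le\delta\Bigl(1+\sum_qw(q)|\cL(q)|\Bigr).
\end{equation}
Indeed, by Markov's inequality the constraints with
$|\cL(u)|+|\cL(v)|>1/\delta$ have probability at most $\delta\sum_qw(q)|\cL(q)|$.
Drawing a random label from each nonempty list satisfies each of the other
agreeing constraints with probability at least $\delta^2$. Hence those have
probability at most $\delta$.

\paragraph{Selectors.}
For a constraint $e=(u,v)$, a function $\chi:\Sigma\to\{0,1\}$ \emph{selects} the
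pairs $(u,a)$ with $\chi(\pi_e(a))=0$ and the pairs $(v,a)$ with $\chi(a)=1$. A
family of such functions is \emph{$k$-universal} if every assignment of bits to
at most $k$ letters extends to a member of the family. Such a family can be
constructed in deterministic time $2^{O(k)}|\Sigma|^{O(1)}$~\cite{NN93,NSS95}. We
use two facts.
\begin{enumerate}
\item[(S1)] If $\sigma$ satisfies $e$, every $\chi$ selects one of
  $(u,\sigma(u))$ and $(v,\sigma(v))$.
\item[(S2)] Suppose that $e$ does not agree, and consider at most $k$ listed
  pairs $(q,a)$ with $q\in e$. Every $k$-universal family contains a function
  that selects none of them.
\end{enumerate}
For (S2), note that avoiding a pair prescribes one value of $\chi$. Two
prescriptions can contradict each other only if $e$ agrees.

\paragraph{Composition with a tree.}
For a rooted subtree $F$ write $\kappa(F)=1+c(F)$. Given a rooted tree $T$, the
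tree $\Phi\circ T$ has a new root and one copy of $T$ for each pair
$(q,a)\in(U\cup V)\times\Sigma$. The root of this copy is joined to the new root
by an edge of cost $w(q)/2$, and all costs in the copy are multiplied by
$w(q)/2$.

A rooted subtree $F$ of $\Phi\circ T$ defines lists: $a\in\cL(q)$ if $F$ enters
the copy $(q,a)$. For a listed pair, let $F_{q,a}$ be the part of $F$ in that
copy. We regard it as a rooted subtree of $T$ with the original costs. Then
\begin{equation}
\label{eq:cost}
  \E_e\sum_{q\in e}\sum_{a\in\cL(q)}\kappa(F_{q,a})
  =\sum_qw(q)\sum_{a\in\cL(q)}\kappa(F_{q,a})=2c(F).
\end{equation}
If $\Phi=\Phi_\delta$ and the formula is unsatisfiable, \eqref{eq:lists} and
$\kappa\ge1$ give
\begin{equation}
\label{eq:agree}
  \Prob_e[e\text{ agrees}]\le\delta(1+2c(F))\le2\delta\kappa(F).
\end{equation}
For a labeling $\sigma$ and a rooted subtree $R$ of $T$, let $\sigma\circ R$ be
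the rooted subtree of $\Phi\circ T$ that enters exactly the copies
$(q,\sigma(q))$ and equals $R$ in each of them. Its cost is $1+c(R)$.

\bigskip\noindent
Random elements of multisets are uniform, counting multiplicity. We write
$\log$ for the binary logarithm and take it to be at least one inside
asymptotic bounds. The size of a formula is its number of clauses.

\subsection{Organisation}
Section~\ref{sec:reduction} defines the reduction, using Lemma~\ref{lem:test} as
a black box. Section~\ref{sec:gap} analyzes its gap, and Section~\ref{sec:time}
chooses the parameters and derives all lower bounds.
Section~\ref{sec:algorithm} contains the algorithm of Theorem~\ref{thm:multi}.
Lemma~\ref{lem:test} is proved in Section~\ref{sec:test}.

\section{Reduction}
\label{sec:reduction}

The input is a 3SAT formula of size $\nu$ and integers $2\le H\le\nu$ and
$k,L,K\ge1$. Each of these four parameters will contribute one factor to the
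gap. Set
\begin{equation}
\label{eq:parameters}
  M=2^L,\qquad A=\frac{kH^2}{42},\qquad \delta=\frac1{MLKkH^2}.
\end{equation}
The \emph{scales} are the numbers $t\in\{2,4,\dotsc,M\}$. Let $T$ and the bundles
of length $\rho$ be given by Lemma~\ref{lem:test}, and let $\Phi=\Phi_\delta$.

We use $\Phi$ twice. Inside a gadget, its labels are hashed as in the overview,
except that each label now carries a copy of $T$. Outside, its labels index
whole rows of $M$ gadgets, and a selector decides in which rows a demand may be
served.

\subsection{Formal definition of the instance}

\paragraph{The gadget.}
Start with $\Phi\circ T$ and split its root into two vertices. The first keeps
the edges to the copies $(q,a)$ with $q\in U$, and the second keeps those with
$q\in V$. Join the two vertices by an edge of cost one, the \emph{bridge}. The
resulting tree is the gadget $G$.

\paragraph{Requests.}
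For each scale $t$, fix a family of hash functions
$g:\Sigma\to\{0,\dotsc,t-1\}$ whose values at any two distinct letters are
uniform and independent. Truncated affine maps over a field of characteristic
two give such a family of size $(|\Sigma|t)^{O(1)}$.

A \emph{request} of scale $t$ is a tuple $\omega=(e,g,B_u,B_v)$. It consists of a
constraint $e=(u,v)$, a hash function $g$ of that scale, and two bundles. All
tuples occur, so the four entries of a random request are independent. At each
\emph{position} $z\in\{0,\dotsc,t-1\}$, the request defines $2\rho$ subsets of
$G$. For $q\in e$ and $1\le j\le\rho$, let
\[
  S_{q,j}(\omega,z)=\bigcup_{a:\ g(\pi_{e,q}(a))=z}
  \bigl(\text{the $j$th group of $B_q$ in the copy $(q,a)$ of $T$}\bigr).
\]
An edge set in $G$ \emph{serves $\omega$ at position $z$} if one of its
components meets all these sets. Such a component meets both halves of $G$, so
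it contains the bridge.

\paragraph{The graph.}
For each $(q,a)\in(U\cup V)\times\Sigma$ and $i\in\{0,\dotsc,M-1\}$, take a copy
$G_{q,a,i}$ of the gadget with all costs multiplied by $w(q)/(2M)$. The graph is
the disjoint union of these copies. We turn it into a tree in
Section~\ref{sec:time}.

\paragraph{The demands.}
A \emph{block} of scale $t$ is one of the $M/t$ intervals
$\{bt,\dotsc,bt+t-1\}$ that partition $\{0,\dotsc,M-1\}$. Fix a $K$-universal
family. There is one demand for each tuple
\[
  (t,I,\omega,e',\chi),
\]
where $t$ is a scale, $I$ is a block and $\omega$ a request of that scale, $e'$ is
a constraint, and $\chi$ belongs to the universal family. The constraint $e'$ is
unrelated to the constraint in $\omega$.

The demand has $2\rho$ groups, indexed in the same way as the sets of $\omega$.
Call $G_{q,a,i}$ \emph{eligible} if $i\in I$, $q\in e'$, and $\chi$ selects $(q,a)$
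with respect to $e'$. Within an eligible gadget $G_{q,a,i}$, the groups of the
demand are the sets of $\omega$ at position $i\bmod t$. They contain no vertices of
other gadgets. Since different gadgets are not connected, the demand is served
if and only if $\omega$ is served at position $i\bmod t$ in some eligible gadget
$G_{q,a,i}$.

For $k=1$ every demand has two groups, and we have an instance of Group Steiner
Forest.

\section{Approximation gap}
\label{sec:gap}

We begin with the satisfiable case.

\begin{lemma}
\label{lem:complete}
If the formula is satisfiable, then $\OPT\le H+3$.
\end{lemma}

\begin{proof}
Let $\sigma$ satisfy all constraints, and let $R$ be a rooted subtree of $T$ of
cost at most $H+1$ that covers all bundles. The edges of $\sigma\circ R$ and the
bridge form a connected subgraph $R^+$ of $G$ of cost at most $H+3$. Consider a
request $\omega=(e,g,B_u,B_v)$ with $e=(u,v)$. Since
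$\pi_e(\sigma(u))=\sigma(v)$, the subgraph $R^+$ serves $\omega$ at the position
$z(\omega)=g(\sigma(v))$.

Buy $R^+$ in $G_{q,\sigma(q),i}$ for all $q$ and $i$. The total cost is at most
$\sum_qM\cdot\frac{w(q)}{2M}(H+3)=H+3$. For a demand $(t,I,\omega,e',\chi)$,
property (S1) gives a question $q\in e'$ such that $(q,\sigma(q))$ is selected.
The block $I$ contains an index $i$ with $i\bmod t=z(\omega)$. The demand is
served in $G_{q,\sigma(q),i}$.
\end{proof}

For the rest of this section, assume that the formula is unsatisfiable.

\subsection{The guarantee for one gadget}

For an edge set $F$ of $G$, let $p_t(F,z)$ be the fraction of requests of scale
$t$ that $F$ serves at position $z$. The next lemma is the main step. Its
right-hand side does not depend on the number of scales.

\begin{lemma}
\label{lem:scales}
For every edge set $F$ of $G$ and every choice of one position $z_t$ per scale,
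\[
  \sum_t t\cdot p_t(F,z_t)\le\frac{5\,c(F)}{A}.
\]
\end{lemma}

\begin{proof}
If $F$ does not contain the bridge, it serves no request. Otherwise, only the
component of the bridge matters. Contracting the bridge turns this component
into a rooted subtree $F'$ of $\Phi\circ T$ with $\kappa(F')\le c(F)$. Let $\cL$ be
its lists, and put
\[
  x_q=\frac1A\sum_{a\in\cL(q)}\kappa(F'_{q,a}).
\]

\smallskip\noindent
\emph{One half of the gadget.}
Fix a scale $t$, a constraint $e=(u,v)$, and a hash function $g$. For $q\in e$,
let
\[
  \cL_g(q)=\{a\in\cL(q):g(\pi_{e,q}(a))=z_t\},
  \qquad
  X_q=\frac1A\sum_{a\in\cL_g(q)}\kappa(F'_{q,a}).
\]
We claim that, for a random bundle $B_q$, the subtree $F'$ meets all of
$S_{q,1}(\omega,z_t),\dotsc,S_{q,\rho}(\omega,z_t)$ with probability at most $X_q$.
If $\cL_g(q)$ is empty, it meets none of them. Otherwise, let $R$ be the union of
the subtrees $F'_{q,a}$ with $a\in\cL_g(q)$, taken within a single copy of $T$.
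This is a rooted subtree with $\kappa(R)\le AX_q$. The request uses the same
bundle in all copies $(q,a)$. Hence $F'$ meets all $\rho$ sets exactly if $R$
covers $B_q$, and the claim follows from Lemma~\ref{lem:test}.

\smallskip\noindent
\emph{Both halves.}
The bundles $B_u$ and $B_v$ are independent. Given $e$ and $g$, the request is
therefore served with probability at most $X_uX_v$. Suppose that $e$ does not
agree. Then $\pi_e(a)\ne b$ for all $a\in\cL(u)$ and $b\in\cL(v)$, so a random $g$
maps both letters to $z_t$ with probability $1/t^2$. Expanding the product gives
$\E_g[X_uX_v]=x_ux_v/t^2$. Consequently,
\begin{equation}
\label{eq:one-scale}
  p_t(F,z_t)\le\Prob_e[e\text{ agrees}]
  +\E_{e=(u,v)}\min\Bigl\{1,\frac{x_ux_v}{t^2}\Bigr\}.
\end{equation}

\smallskip\noindent
\emph{Summing over the scales.}
Let $y=\sqrt{x_ux_v}$. Since the scales are powers of two,
\[
  \sum_tt\min\Bigl\{1,\frac{y^2}{t^2}\Bigr\}
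  =\sum_{t\le y}t+\sum_{t>y}\frac{y^2}{t}\le4y\le2(x_u+x_v).
\]
By \eqref{eq:cost}, the last expression has expectation $4c(F')/A\le4c(F)/A$.
The scales sum to less than $2M$. Thus \eqref{eq:agree} and
\eqref{eq:parameters} give
\[
  \sum_tt\cdot\Prob_e[e\text{ agrees}]\le4M\delta\,\kappa(F')
  \le\frac{4c(F)}{kH^2}\le\frac{c(F)}A .
\]
Multiplying \eqref{eq:one-scale} by $t$ and summing proves the lemma.
\end{proof}

\subsection{The guarantee for the whole instance}

Lemma~\ref{lem:scales} implies that a cheap solution serves some request in only
a few gadgets of some block. A selector then makes all of those gadgets
ineligible.

\begin{lemma}
\label{lem:sound}
If the formula is unsatisfiable, every feasible solution costs more than
$KLA/20$.
\end{lemma}

\begin{proof}
Let $F$ be an edge set with $c(F)\le KLA/20$. Let $F_{q,a,i}$ be its part in
$G_{q,a,i}$, regarded as an edge set of $G$ with the original costs. Then
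\[
  c(F)=\sum_{q,a,i}\frac{w(q)}{2M}\,c(F_{q,a,i}).
\]
Choose a random scale $t$. Then choose independently a block $I$ and a request
$\omega$ of that scale, and a constraint $e'$. Let $Z$ count the triples $(q,a,i)$
with $q\in e'$ and $i\in I$ for which $F_{q,a,i}$ serves $\omega$ at position
$i\bmod t$. Given $t$, a fixed index lies in $I$ with probability $t/M$. By
Lemma~\ref{lem:scales},
\[
  \E[Z]=\frac1L\sum_{q,a,i}\frac{w(q)}M\sum_tt\cdot p_t(F_{q,a,i},\,i\bmod t)
  \le\frac{10\,c(F)}{LA}\le\frac K2 .
\]
Hence $\Prob[Z>K]\le1/2$.

Now list the pair $(q,a)$ if $F$ contains the bridge of $G_{q,a,i}$ for some $i$.
The cost of these bridges shows that $\sum_qw(q)|\cL(q)|\le2Mc(F)$. By
\eqref{eq:lists} and \eqref{eq:parameters},
\[
  \Prob[e'\text{ agrees}]\le\delta+2M\delta\,c(F)\le\frac18+\frac1{420}<\frac12 .
\]
There is thus an outcome $(t,I,\omega,e')$ for which $Z\le K$ and $e'$ does not
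agree. The triples counted by $Z$ involve at most $K$ pairs $(q,a)$. All of these
pairs are listed, because serving a request requires the bridge. By (S2), the
universal family contains a function $\chi$ that selects none of them. The demand
$(t,I,\omega,e',\chi)$ is not served.
\end{proof}

Since $H+3\le5H/2$, the ratio between the bounds of Lemmas~\ref{lem:sound}
and~\ref{lem:complete} is
\begin{equation}
\label{eq:gap}
  \frac{kKLH^2}{840\,(H+3)}\ge\frac{kKLH}{2100}.
\end{equation}

\section{Running time and proof of the main theorem}
\label{sec:time}

\paragraph{Size of the instance.}
Let
\[
  \Lambda=\bigl(H\log H+L+\log(kK)\bigr)\log\nu+k+K .
\]
The tree $T$, its bundles, the instance $\Phi$, the hash families, and the
universal family can each be constructed in time $2^{O(\Lambda)}$. Every vertex and
every demand is indexed by a constant number of elements of these objects and
of $\{0,\dotsc,M\}$. Hence the reduction takes time $2^{O(\Lambda)}$.

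\paragraph{Passing to a tree with unit costs.}
If the whole forest does not serve all demands, the formula is unsatisfiable by
Lemma~\ref{lem:complete}, and we can stop. Otherwise, note that the costs lie in
$(0,1]$ and have a common denominator $D=2^{O(\Lambda)}$. Replace each edge of cost
$c$ by a path of $Dc$ unit edges. Let $W$ be the total number of edges obtained.
Attach every component to one new vertex by its own path of $W+1$ unit edges.
An optimal solution costs at most $W$, so it contains none of these paths
entirely. Thus the optimum is multiplied by exactly $D$, and the size remains
$N\le2^{O(\Lambda)}$.

\paragraph{Choice of parameters.}
Assume that $\nu$ is large. For an integer $x$ with $\log^4\nu\le x\le\nu$, set
\begin{equation}
\label{eq:choice}
  K=x,\qquad L=\Bigl\lfloor\frac x{\log\nu}\Bigr\rfloor,\qquad
  H=\Bigl\lfloor\frac x{\log\nu\,\log x}\Bigr\rfloor,\qquad k\in\{1,x\}.
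\end{equation}
Then $\Lambda=O(x)$ and hence $\log N=O(x)$. The gap \eqref{eq:gap} is
\begin{equation}
\label{eq:final-gap}
  \Omega\Bigl(\frac{k\,x^3}{\log^2\nu\,\log x}\Bigr).
\end{equation}

Let $k=1$ and $x=\lceil\log\nu\rceil^C$, where $C>\max\{3,3/\varepsilon\}$ is a
fixed integer. We may assume $\varepsilon<1$. For large $\nu$, the gap is at least
$x^{3-3/C}$, which exceeds $\log^{3-\varepsilon}N=O(x^{3-\varepsilon})$. An
algorithm with this rate therefore decides satisfiability. If it runs in time
quasi-polynomial in $N$, the total time is $2^{x^{O(1)}}$, which is
quasi-polynomial in $\nu$.

For the second statement, let $k=1$ and $x=\lceil\nu^{1/4}\rceil$. Then
\eqref{eq:final-gap} is $\Omega((x/\log x)^3)$. This exceeds
$\gamma(\log N/\log\log N)^3$ if $\gamma$ is a small enough constant. A
polynomial-time algorithm with that rate decides 3SAT in time
$2^{O(\nu^{1/4})}$. A formula on $m$ variables has $O(m^3)$ distinct clauses, so
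this contradicts ETH.

Subject to Lemma~\ref{lem:test}, the proof of Theorem~\ref{thm:main} is complete.
Taking $k=x$ and $x=\lceil\log\nu\rceil^C$ gives a gap of at least $x^{4-3/C}$. In
the same way, this proves the lower bound of Theorem~\ref{thm:multi}.

\begin{proof}[Proof of Corollary~\ref{cor:deterministic}]
We only need the tree $T$ of Lemma~\ref{lem:test}, with $x=\lceil\log\nu\rceil^C$
and $H$ as in \eqref{eq:choice}. It is constructed in time $2^{O(x)}$, and
$H\ge x^{1-2/C}$ for large $\nu$.

For Group Steiner Tree, let $k=x$ and ask for a rooted subtree that meets all
groups of all bundles. The optimum is at most $H+1$ if the formula is
satisfiable and at least $kH^2/42-1$ otherwise. The gap is $\Omega(xH)$.

For Submodular Orienteering, let $k=1$ and replace each edge by two opposite
arcs. Ask for a walk from the root to the root of length at most $2H$ that meets
as many groups as possible. The vertex sets of such walks are exactly those of
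the rooted subtrees of cost at most $H$. The best walk meets all groups if the
formula is satisfiable and at most a fraction $42(H+1)/H^2$ otherwise. The gap
is $\Omega(H)$.
\end{proof}

\section{Algorithm for demands with many groups}
\label{sec:algorithm}

We now prove the upper bound of Theorem~\ref{thm:multi}. We use the following
consequence of Submodular Orienteering. It is
Theorem~1(i) of Belgi and Nutov~\cite{BN26} with witness bound $n$.

\begin{theorem}[\cite{BN26}]
\label{thm:collect}
There is a deterministic polynomial-time algorithm with the following
guarantee, for some $\alpha=O(\log n)$. It receives an undirected graph with
nonnegative costs, a root, a budget $B>0$, and a normalized monotone submodular
function $f$ on the vertices. It returns a tree $R$ through the root with
$c(R)\le\alpha B$ such that $f(V(R))\ge f(V(R^*))/2$ for every tree $R^*$ through
the root of cost at most $B$.
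\end{theorem}

Our algorithm follows the one for pairs in~\cite[Section~4.1]{BN26}, from which
we take the idea of offering dyadic unions of successive trees. That algorithm
requests the two groups of a demand in turn. Doing this with $r$ groups would
lose a factor $r$. We instead request all missing groups at once and normalize
their total reward to one.

Check that the instance is feasible, contract the edges of cost zero, and delete
the demands that a single vertex serves. Let $c_{\min}$ be the least remaining
edge cost. A \emph{trial} consists of a root and a budget $B=2^ic_{\min}$, where
$i\ge0$ and $B$ is at most twice the total cost of the graph. There are
polynomially many trials. The algorithm repeats the following step until all
demands are served.

\paragraph{One step.}
Suppose that $j$ demands remain. Let $P$ be the least power of two with $P\ge8j$,
and let $h=\lceil1+\ln r\rceil$. Each trial maintains a set $\mathcal R_D$ of
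\emph{pending} groups for every remaining demand $D$. Initially all groups are
pending. The trial runs $P$ phases, and each phase makes $h$ calls to
Theorem~\ref{thm:collect} with the reward
\[
  f(X)=\sum_{D:\ \mathcal R_D\ne\emptyset}
  \frac{|\{S\in\mathcal R_D:S\cap X\ne\emptyset\}|}{|\mathcal R_D|}.
\]
After each call, the groups met by the returned tree cease to be pending. At the
end of a phase, every demand with $\mathcal R_D=\emptyset$ records a
\emph{completion}, and all its groups become pending again.

For each dyadic interval of phases, including single phases, the trial
\emph{offers} the union of the trees returned in that interval. This union is
connected through the root. Among the offers of all trials, we buy one of
minimum cost per remaining demand served.

\begin{lemma}
\label{lem:density}
The offer bought costs $O(\alpha h\log P)\cdot\OPT/j$ per remaining demand that it
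serves.
\end{lemma}

\begin{proof}
Assign every remaining demand to a component of an optimal forest that serves
it. At most $j$ components are used, and each has positive cost. Consider one
of them, $R^*$, with $b\ge1$ assigned demands. Take a trial whose root lies in
$R^*$ and whose budget satisfies $c(R^*)\le B\le2c(R^*)$. Let $Z$ be its total
number of completions.

Between two resets, a demand contributes at most $1+\frac12+\dots+\frac1r\le h$
to the rewards of the returned trees. The total reward is therefore at most
$h(Z+j)$. There are at most $2Z/b$ phases in which at least $b/2$ of the assigned
demands complete. During any other phase, at least $b/2$ of them have pending
groups throughout. Then $f(V(R^*))\ge b/2$ in every call, and the phase earns
reward at least $hb/4$. There are at most $4(Z+j)/b$ such phases. Together,
\[
  Pb\le6Z+4j .
\]

Each completion determines the interval of phases since the preceding reset of
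its demand, or since the start. The offer of the smallest dyadic interval
containing this interval serves the demand. Different completions of one demand
have disjoint intervals, and so they give different dyadic intervals. Indeed, an
interval either is a single phase or contains both middle phases of its
smallest dyadic superset. Thus the offers of the trial serve at least $Z$
demands, counted with multiplicity. Each phase lies in $1+\log P$ dyadic
intervals, so the offers cost at most $(1+\log P)Ph\alpha B$ in total.

Sum over the at most $j$ components. Their offers serve at least
$(Pj-4j^2)/6\ge Pj/12$ demands with multiplicity, at total cost at most
$2(1+\log P)Ph\alpha\OPT$. The lemma follows by averaging.
\end{proof}

If a step serves $b$ of the $j$ remaining demands, then
$b/j\le\frac1j+\dots+\frac1{j-b+1}$. Since $P\le16d$, the total cost over all
steps is $O(\alpha h\log^2d)\cdot\OPT$. This gives the rate claimed in
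Theorem~\ref{thm:multi}.

\section{Deterministic test trees}
\label{sec:test}

It remains to prove the lemma from the overview.

\testtree*

We first construct a tree with single groups, which settles the case $k=1$. One
further composition produces the bundles.

\subsection{Small sample spaces for products}

Each group of the recursive tree is assembled from many groups of the previous
level. Allowing all combinations would make the number of groups doubly
exponential in $H$. We avoid this with the generator of Impagliazzo, Nisan, and
Wigderson~\cite{INW94}. The important feature of the following bound is that it
is linear in $|\Omega|$.

\begin{lemma}
\label{lem:products}
Given a nonempty multiset $\Omega$, an integer $m\ge2$, and $0<\eta\le1/2$, one can
construct a multiset $\mathcal X$ of $m$-tuples over $\Omega$ of size
$|\Omega|\cdot(m/\eta)^{O(\log m)}$, in deterministic time polynomial in this
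bound, such that all functions $f_1,\dotsc,f_m:\Omega\to[0,1]$ satisfy
\[
  \Bigl|\,\E_{x\in\mathcal X}\prod_{i=1}^mf_i(x_i)
  -\prod_{i=1}^m\E_{y\in\Omega}f_i(y)\Bigr|\le\eta .
\]
\end{lemma}

\begin{proof}
We may assume that $m$ is a power of two. Let $\lambda=\eta/m$. On any vertex set,
one can construct a regular multigraph of degree $\lambda^{-O(1)}$ whose
nontrivial normalized eigenvalues have absolute value at most $\lambda$. For this,
take a power of an explicit constant-degree expander, see~\cite{HLW06}. If
$(x,y)$ is a random oriented edge and $f,f'$ take values in $[0,1]$, then
$|\E[f(x)f'(y)]-\E[f]\,\E[f']|\le\lambda$.

Let $\mathcal X_1=\Omega$. To obtain $\mathcal X_{2i}$, place such a graph on
$\mathcal X_i$ and concatenate the two ends of each oriented edge. This multiplies
the size by $\lambda^{-O(1)}$. The errors satisfy $\eta_1=0$ and
$\eta_{2i}\le2\eta_i+\lambda$. Hence $\mathcal X_m$ has error at most
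$(m-1)\lambda\le\eta$.
\end{proof}

\subsection{The recursive tree}

In this subsection, let $\eta=1/(60H^4)$ and $\Phi=\Phi_\eta$, with alphabet
$\Sigma$. The tree $T_0$ is a single vertex, and its only group consists of that
vertex. For $h=1,\dotsc,H$, let $T_h=\Phi\circ T_{h-1}$. Its multiset of groups has
one member for each combination of
\begin{enumerate}
\item a constraint $e=(u,v)$,
\item a function $\chi:\Sigma\to\{0,1\}$ from the sample space of
  Lemma~\ref{lem:products} with $\Omega=\{0,1\}$ and $m=|\Sigma|$, and
\item a tuple $(S_{q,a})_{q\in e,\,a\in\Sigma}$ from the sample space of
  Lemma~\ref{lem:products}, where $\Omega$ is the multiset of groups of $T_{h-1}$
  and $m=2|\Sigma|$.
\end{enumerate}
Both sample spaces have error $\eta$. The group is the union, over all pairs
$(q,a)$ that $\chi$ selects with respect to $e$, of the set $S_{q,a}$ in the copy
$(q,a)$.

We have $|\Sigma|\le H^{O(1)}$. Each level therefore multiplies the numbers of
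vertices and groups by at most
$\nu^{O(\log H)}\cdot2^{O(\log^2H)}=\nu^{O(\log H)}$, where we use $H\le\nu$. It
multiplies the common denominator of the costs by $2|E|$. Hence $T_H$ and its
groups are constructed in time $\nu^{O(H\log H)}$.

\begin{lemma}
\label{lem:depth}
If the formula is satisfiable, some rooted subtree of $T_H$ of cost $H$ meets all
groups. Otherwise, every rooted subtree $F$ of $T_H$ meets at most the fraction
$20\kappa(F)/H^2$ of the groups.
\end{lemma}

\begin{proof}
If $\sigma$ satisfies all constraints, let $R_0=T_0$ and $R_h=\sigma\circ R_{h-1}$.
Then $c(R_h)=h$. By (S1) and induction, $R_h$ meets all groups of $T_h$.

Assume now that the formula is unsatisfiable. For a rooted subtree $F$ of $T_h$,
let $\mu(F)$ be the fraction of groups that it misses. Define
\[
  J(F)=\min\{2,-\ln\mu(F)\},\qquad
  \varphi(F)=-\ln\frac{1+\mu(F)}2\in[0,\ln2],
\]
where $J(F)=2$ if $\mu(F)=0$. With $\beta_h=h^2/20$, we show by induction on $h$
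that
\begin{equation}
\label{eq:induction}
  \beta_hJ(F)\le c(F)+\tfrac12 .
\end{equation}
This proves the lemma, since $1-\mu(F)\le J(F)$. The case $h=0$ is trivial, so let
$h\ge1$.

\smallskip\noindent
\emph{One child.}
We first note that every rooted subtree satisfies
\begin{equation}
\label{eq:quadratic}
  J\ge2\varphi+\varphi^2 .
\end{equation}
The right-hand side is less than $2$ because $\varphi\le\ln2$. For $\mu>0$, put
$\theta=(1-\mu)/(1+\mu)=e^\varphi-1\ge\varphi$. Then $\mu e^{2\varphi}=1-\theta^2$,
and so $-\ln\mu\ge2\varphi+\theta^2$. This gives \eqref{eq:quadratic}.

We claim that every rooted subtree $F'$ of $T_{h-1}$ satisfies
\begin{equation}
\label{eq:child}
  2\beta_h\varphi(F')\le\kappa(F').
\end{equation}
For $h=1$, the left-hand side is less than one. For $h\ge2$, we have
\[
  \frac{(\beta_h-\beta_{h-1})^2}{\beta_{h-1}}=\frac{(2h-1)^2}{20(h-1)^2}\le\frac12 .
\]
The inequality between arithmetic and geometric means thus gives
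$2(\beta_h-\beta_{h-1})\varphi\le\beta_{h-1}\varphi^2+\frac12$. By
\eqref{eq:quadratic} and the induction hypothesis,
\[
  2\beta_h\varphi(F')
  \le\beta_{h-1}\bigl(2\varphi(F')+\varphi(F')^2\bigr)+\tfrac12
  \le\beta_{h-1}J(F')+\tfrac12\le c(F')+1 .
\]

\smallskip\noindent
\emph{One constraint.}
Let $F$ be a rooted subtree of $T_h$ with lists $\cL$. Fix a constraint $e$ that
does not agree. All products below range over listed pairs $(q,a)$ with $q\in e$.
The subtree $F$ misses a group exactly if $F_{q,a}$ misses $S_{q,a}$ for every
selected listed pair. By Lemma~\ref{lem:products}, for fixed $\chi$ this has
probability at least
\[
  \prod_{(q,a)\text{ selected}}\mu(F_{q,a})-\eta .
\]
Collect the factors according to the letter $b=\pi_{e,q}(a)$. The product then
has the form $\prod_bf_b(\chi(b))$ with $f_b:\{0,1\}\to[0,1]$. Since $e$ does not
agree, the listed pairs with letter $b$ all belong to the same question. They are
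all selected for one value of $\chi(b)$, and none is selected for the other. The
mean of $f_b$ is therefore
\[
  \frac12\Bigl(1+\prod_{\pi_{e,q}(a)=b}\mu(F_{q,a})\Bigr)
  \ge\prod_{\pi_{e,q}(a)=b}\frac{1+\mu(F_{q,a})}2 .
\]
Here we repeatedly used $2(1+yy')\ge(1+y)(1+y')$ for $y,y'\in[0,1]$. We apply
Lemma~\ref{lem:products} again, now to $\chi$. Given $e$, the subtree $F$ misses a
random group with probability at least $\exp(-Y_e)-2\eta$, where
\[
  Y_e=\sum_{q\in e}\sum_{a\in\cL(q)}\varphi(F_{q,a}).
\]

\smallskip\noindent
\emph{Averaging over the constraints.}
If $c(F)\ge2\beta_h$, then \eqref{eq:induction} follows from $J\le2$. So assume
$c(F)<2\beta_h$. Define $Y_e$ by the same formula for all constraints. By
\eqref{eq:child} and \eqref{eq:cost}, we have $\E_e[Y_e]\le c(F)/\beta_h$. Jensen's
inequality and \eqref{eq:agree} give
\[
  \mu(F)\ge\E_e[\exp(-Y_e)]-\Prob_e[e\text{ agrees}]-2\eta
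  \ge\exp\Bigl(-\frac{c(F)}{\beta_h}\Bigr)-\eta\,(3+2c(F)).
\]
The last term is at most $\eta(3+H^2/5)\le4\eta H^2=1/(15H^2)$. The exponential
is at least $\exp(-2)>2/15$. Therefore
\[
  \mu(F)\ge\exp\Bigl(-\frac{c(F)}{\beta_h}\Bigr)\Bigl(1-\frac1{2H^2}\Bigr)
  \ge\exp\Bigl(-\frac{c(F)}{\beta_h}-\frac1{H^2}\Bigr).
\]
Since $\beta_h/H^2\le1/2$, this proves \eqref{eq:induction}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:test}}

For $k=1$, take $T=T_H$ and let every group form its own bundle. The claims follow
from Lemma~\ref{lem:depth}.

For $k\ge2$, let $\delta'=1/(kH^2)$ and $T=\Phi_{\delta'}\circ T_H$. Fix a
$k$-universal family $\chi_1,\dotsc,\chi_\rho$ on the alphabet of $\Phi_{\delta'}$.
There is one bundle for each pair $(e,S)$ of a constraint of $\Phi_{\delta'}$ and a
group of $T_H$. Its $j$th group is the union of the copies of $S$ in the copies
$(q,a)$ that $\chi_j$ selects with respect to $e$. The instance $\Phi_{\delta'}$ has
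size $\nu^{O(\log(kH))}$, so the running time and the third property are as
claimed.

Suppose that the formula is satisfiable. Let $\sigma$ satisfy all constraints of
$\Phi_{\delta'}$, and let $R$ be the subtree from Lemma~\ref{lem:depth}. Then
$\sigma\circ R$ costs $H+1$, and by (S1) it covers every bundle.

Otherwise, let $F$ be any rooted subtree of $T$. For a random bundle $(e,S)$, let
$Z$ be the number of listed pairs $(q,a)$ with $q\in e$ for which $F_{q,a}$ meets
$S$. By Lemma~\ref{lem:depth} and \eqref{eq:cost},
\[
  \E[Z]\le\frac{40\,c(F)}{H^2}.
\]
If $Z\le k$ and $e$ does not agree, then by (S2) some $\chi_j$ selects none of these
pairs. In that case $F$ misses the $j$th group of the bundle. By Markov's
inequality and \eqref{eq:agree}, the fraction of covered bundles is at most
\[
  \Prob[Z>k]+\Prob[e\text{ agrees}]
  \le\frac{40\,c(F)}{kH^2}+\frac{2\kappa(F)}{kH^2}
  \le\frac{42\,\kappa(F)}{kH^2}.
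\]
This proves Lemma~\ref{lem:test}. \qed

\begin{thebibliography}{AAABN06}

\bibitem[AAABN06]{AAABN06}
N.~Alon, B.~Awerbuch, Y.~Azar, N.~Buchbinder, and J.~Naor.
A general approach to online network optimization problems.
\emph{ACM Transactions on Algorithms}, 2(4), 2006.

\bibitem[ABLP91]{ABLP91}
N.~Alon, A.~Bar-Noy, N.~Linial, and D.~Peleg.
A lower bound for radio broadcast.
\emph{Journal of Computer and System Sciences}, 43(2), 1991.

\bibitem[ALMSS98]{ALMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy.
Proof verification and the hardness of approximation problems.
\emph{Journal of the ACM}, 45(3), 1998.

\bibitem[APV26]{APV26}
Y.~Azar, D.~Panigrahi, and O.~Vardi.
Approximation barriers for Directed Steiner Tree, Santa Claus, and unrelated
machine makespan. arXiv:2612.30711, 2026.

\bibitem[AS98]{AS98}
S.~Arora and S.~Safra.
Probabilistic checking of proofs: a new characterization of NP.
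\emph{Journal of the ACM}, 45(1), 1998.

\bibitem[BN26]{BN26}
A.~Belgi and Z.~Nutov.
Group Steiner Tree and directed submodular orienteering.
arXiv:2612.31745, 2026.

\bibitem[CEGS11]{CEGS11}
C.~Chekuri, G.~Even, A.~Gupta, and D.~Segev.
Set connectivity problems in undirected graphs and the directed Steiner network
problem. \emph{ACM Transactions on Algorithms}, 7(2), 2011.

\bibitem[CGL15]{CGL15}
P.~Chalermsook, F.~Grandoni, and B.~Laekhanukit.
On survivable set connectivity. In \emph{Proceedings of SODA}, 2015.

\bibitem[CP05]{CP05}
C.~Chekuri and M.~P\'al.
A recursive greedy algorithm for walks in directed graphs.
In \emph{Proceedings of FOCS}, 2005.

\bibitem[DFHS08]{DFHS08}
E.~D. Demaine, U.~Feige, M.~Hajiaghayi, and M.~R. Salavatipour.
Combination can be hard: approximability of the unique coverage problem.
\emph{SIAM Journal on Computing}, 38(4), 2008.

\bibitem[GKR00]{GKR00}
N.~Garg, G.~Konjevod, and R.~Ravi.
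A polylogarithmic approximation algorithm for the group Steiner tree problem.
\emph{Journal of Algorithms}, 37(1), 2000.

\bibitem[HK03]{HK03}
E.~Halperin and R.~Krauthgamer.
Polylogarithmic inapproximability. In \emph{Proceedings of STOC}, 2003.

\bibitem[HKKSW07]{HKKSW07}
E.~Halperin, G.~Kortsarz, R.~Krauthgamer, A.~Srinivasan, and N.~Wang.
Integrality ratio for group Steiner trees and directed Steiner trees.
\emph{SIAM Journal on Computing}, 36(5), 2007.

\bibitem[HLW06]{HLW06}
S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bulletin of the American Mathematical Society}, 43(4), 2006.

\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson.
Pseudorandomness for network algorithms. In \emph{Proceedings of STOC}, 1994.

\bibitem[LY94]{LY94}
C.~Lund and M.~Yannakakis.
On the hardness of approximating minimization problems.
\emph{Journal of the ACM}, 41(5), 1994.

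\bibitem[NN93]{NN93}
J.~Naor and M.~Naor.
Small-bias probability spaces: efficient constructions and applications.
\emph{SIAM Journal on Computing}, 22(4), 1993.

\bibitem[NPS11]{NPS11}
J.~Naor, D.~Panigrahi, and M.~Singh.
Online node-weighted Steiner tree and related problems.
In \emph{Proceedings of FOCS}, 2011.

\bibitem[NSS95]{NSS95}
M.~Naor, L.~J. Schulman, and A.~Srinivasan.
Splitters and near-optimal derandomization.
In \emph{Proceedings of FOCS}, 1995.

\bibitem[Raz98]{Raz98}
R.~Raz. A parallel repetition theorem.
\emph{SIAM Journal on Computing}, 27(3), 1998.

\bibitem[Roh26]{Roh26}
L.~Rohwedder.
Approximating Submodular Orienteering via rooted subgraph decomposition.
arXiv:2611.03212, 2026.

\end{thebibliography}

\end{document}
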